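\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathrm D}
\newcommand{\W}{\mathrm W}
\newcommand{\bB}{\mathbf B}
\newcommand{\bH}{\mathbf H}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bM}{\mathbf M}
\newcommand{\bT}{\mathbf T}

\begin{document}

\title[Brown measures of polynomials in semicircular variables]{Brown measures of polynomials in semicircular variables.\\ Support and absolute continuity from the Wick map}
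\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Brown measure, free Wick polynomials, semicircular systems, circular systems, linear pencils, non-Hermitian random matrices}
\subjclass[2020]{46L54, 47A10, 60B20}

\maketitle

\section{Introduction}

The Brown measure \cite{Brown} extends the eigenvalue distribution of a matrix to non-normal operators in a finite von Neumann algebra. It is defined as the Laplacian of a logarithmic determinant, and this gives little control over it. In general it can be arbitrarily singular, and its support can be much smaller than the spectrum.

Polynomials $P(s)$ in free semicircular variables are basic examples, being the limits of polynomials in independent GUE or Ginibre matrices. Strong convergence \cite{HT} confines the eigenvalues of these matrices to neighbourhoods of the spectrum of $P(s)$. Their empirical distribution converges to the Brown measure of $P(s)$. This was shown by Cook, Guionnet and Husson \cite{CGH} for quadratic polynomials in Ginibre matrices, and recently by Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} for arbitrary GUE polynomials. Two questions about the limit then arise. Does it fill the spectrum? Does it have a density?

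Answers are known for special classes. These include self-adjoint polynomials \cite{SS}, $R$-diagonal elements \cite{HL}, and sums with a free circular or imaginary semicircular element \cite{BYZ,HH}. Alt and Kr\"uger \cite{AK1,AK2} treat operator-valued circular elements under lower bounds on the covariance, which linearizations of polynomials do not satisfy in general. Without such assumptions one has a numerical method \cite{BSS}, an enclosure for the eigenvalues of Kronecker matrices \cite{AEKN}, and Miyagawa's description of the spectrum \cite{Miy}. As far as we know, both questions have remained open for general polynomials, even for polynomials in circular variables without adjoints.

Ebrahimi-Fard, Patras, Tapia and Zambotti \cite{EPTZ} describe free Wick polynomials as the values of one linear map on the tensor algebra, obtained by letting the inverse of the moment character act on words. This map is centred by construction, and it can be applied to a whole series at once. We apply it to the geometric series of a tuple $T$ of matrices. The result is the inverse of a linear pencil, whose expectation, determinant and first Wick coefficients are all explicit in $T$. Every Hermitized resolvent has this form, so that the two questions become questions about the invariant subspaces of $T$.

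In this way we answer both. For every square matrix $P$ of polynomials, \emph{the support of the Brown measure of $P(s)$ is the whole spectrum}. The measure consists of finitely many atoms, a length density on an algebraic curve, and an area density which is positive almost everywhere on the spectrum (Theorem \ref{thm:main}). \emph{A non-constant polynomial in circular variables has an absolutely continuous Brown measure} (Corollary \ref{cor:circ}). For a non-constant scalar polynomial in semicircular variables, a singular part can occur only if it is a polynomial in some $Q$ whose values on Hermitian matrices all have spectra symmetric about one line (Theorem \ref{thm:scalar}). It follows from the support theorem that the spectrum of any GUE polynomial converges in Hausdorff distance to the support of its limiting eigenvalue distribution.

Sections \ref{s:brown} and \ref{s:tuples} collect facts on determinants and on tuples of matrices. Wick pencils are introduced in Section \ref{s:wick}. Section \ref{s:herm} uses them to remove the regularization from the Hermitized resolvent of an irreducible pencil, and Section \ref{s:fam} deals with holomorphic families of such pencils. Matrices of polynomials are treated in Section \ref{s:matrix} and scalar polynomials in Section \ref{s:scalar}.

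Throughout, $R=\C\langle x_1,\dots,x_n\rangle$, and $s=(s_1,\dots,s_n)$ is a standard free semicircular system in a von Neumann algebra $\mathcal M$ with faithful normal tracial state $\tau$. The trace $\Tr$ on $M_k=M_k(\C)$ is not normalized, and $\E=\id\otimes\tau$. We regard $M_k$ and $\mathcal M$ as subalgebras of $M_k\otimes\mathcal M$. Sums over $j$ run from $1$ to $n$.

\section{Determinants and Brown measures}\label{s:brown}

For $X\in M_k\otimes\mathcal M$ put
\[
 \D(X)=(\Tr\otimes\tau)\log(X^*X)\in[-\infty,\infty).
\]
This is a multiple of the logarithm of the Fuglede--Kadison determinant. We recall its properties from \cite{Brown,HS}. It is additive on products, and over the diagonal blocks of a block triangular matrix. It equals $\log|\det X|^2$ on $M_k$. Along a smooth path of invertible elements its derivative is $2\Re(\Tr\otimes\tau)(X^{-1}\dot X)$. If $X(\lambda)$ is holomorphic, then $\D(X(\lambda))$ is subharmonic or identically $-\infty$.

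The \emph{Brown measure} of $X$ is the probability measure $\mu_X$ such that
\begin{equation}\label{eq:brown}
 \D(\lambda-X)=2k\int\log|\lambda-z|\,d\mu_X(z),
 \qquad\text{that is,}\qquad
 \mu_X=\frac1{\pi k}\,\partial\bar\partial\,\D(\lambda-X).
\end{equation}
It is carried by the spectrum $\sigma(X)$, and $\mu_{f(X)}=f_*\mu_X$ for every polynomial $f$. If $e$ is a projection with $Xe=eXe$, then $\mu_X$ dominates the Brown measure of $eXe$ multiplied by the normalized trace of $e$. Taking for $e$ the range projection of a Riesz idempotent, we see that \emph{every isolated point of $\sigma(X)$ is an atom of $\mu_X$}.

The inclusion $\supp\mu_X\subset\sigma(X)$ can be strict. For example, an $R$-diagonal element whose inverse is square integrable but unbounded has a disc as its spectrum and an annulus as the support of its Brown measure \cite{HL}.

We also use three facts of real algebraic geometry \cite{BCR,vdD}. Semialgebraic sets are closed under projections, so that limits and derivatives of semialgebraic functions are semialgebraic. A semialgebraic subset of the plane with empty interior lies in a real algebraic curve, and a semialgebraic function on the plane is real analytic outside such a curve. Finally, the members of a semialgebraic family of functions on an interval are piecewise $C^1$ and monotone, with a uniform bound on the number of pieces.

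\section{Tuples of matrices}\label{s:tuples}

Let $T=(T_1,\dots,T_n)\in M_k^n$. We write $T^*=(T_1^*,\dots,T_n^*)$, and $T_u=T_{j_1}\cdots T_{j_r}$ for a word $u=j_1\cdots j_r$. Two tuples are \emph{similar} if they are simultaneously conjugate. A tuple is \emph{irreducible} if it has no non-trivial common invariant subspace. By Burnside's theorem this means that it generates $M_k$ as a unital algebra, which is an open condition.

Let $\rho(T)$ be the spectral radius of the positive map $\eta_T(X)=\sum_jT_jXT_j^*$. It is continuous in $T$ and invariant under similarity and under $T\mapsto T^*$. In terms of the Hilbert--Schmidt norm,
\begin{equation}\label{eq:rho}
 \rho(T)=\lim_{r\to\infty}\Big(\sum_{|u|=r}\|T_u\|_2^2\Big)^{1/r}.
\end{equation}
The limit is decreasing along the powers of two, so $\rho$ is subharmonic along holomorphic families.

The Perron--Frobenius theorem \cite{EH} gives a non-zero $Y\ge0$ with $\eta_T(Y)=\rho(T)Y$. The range of any $Y\ge0$ satisfying $\eta_T(Y)\le CY$ is invariant under $T$. For irreducible $T$, such a $Y$ is therefore zero or invertible. If $Y>0$ and $\eta_T(Y)\le Y$, then the tuple $S_j=Y^{-1/2}T_jY^{1/2}$ is a \emph{row contraction}, that is, $\sum_jS_jS_j^*\le1$.

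The next lemma is familiar from the theory of finitely correlated states, cf.\ \cite{FNW}.

\begin{lemma}\label{lem:rigid}
Let $T$ and $T'$ be direct sums of irreducible tuples, with $\rho(T)\le1$ and $\rho(T')\le1$. If the equation $X=\sum_jT_jXT_j'^*$ has a non-zero solution, then there is $U\ne0$ with $T_jU=UT'_j$ for all $j$.
\end{lemma}

\begin{proof}
Passing to a non-zero block of $X$, we may assume that both tuples are irreducible. After similarities, we may also assume that both are row contractions and that $\|X\|=1$. Let $y$ be a unit vector in $\ker(1-X^*X)$. Then
\[
 1=\langle Xy,Xy\rangle=\sum_j\langle T_j^*Xy,\,XT_j'^*y\rangle ,
\]
while $\sum_j\|T_j^*Xy\|^2\le1$ and $\sum_j\|XT_j'^*y\|^2\le\sum_j\|T_j'^*y\|^2\le1$. Equality in the Cauchy--Schwarz inequality gives $XT_j'^*y=T_j^*Xy$ and $\|XT_j'^*y\|=\|T_j'^*y\|$. Hence $\ker(1-X^*X)$ is invariant under $T'^*$, and so it is the whole space. Thus $XT_j'^*=T_j^*X$. By Schur's lemma $X$ is invertible, and we take $U=(X^*)^{-1}$.
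\end{proof}

\section{Free Wick pencils}\label{s:wick}

The free Wick map of \cite[Section 4]{EPTZ} is $\W=(\id\otimes\Phi^{-1})\Delta$. Here $\Delta$ is the coproduct of the double tensor algebra, and $\Phi^{-1}$ is the convolution inverse of the moment character $\Phi$. The map is centred, since $\Phi\circ\W=\Phi*\Phi^{-1}$ is the counit. We restrict it to words in $s_1,\dots,s_n$, whose span we identify with $R$. Only the second free cumulants of $s$ are non-zero, so the recursion of \cite[Section 5.2]{EPTZ} and \cite{Ans} reads
\begin{equation}\label{eq:rec}
 \W(1)=1,\qquad \W(x_i)=x_i,\qquad \W(x_ix_jy)=x_i\W(x_jy)-\delta_{ij}\W(y).
\end{equation}
The operators $W_u=\W(x_u)(s)$ are orthonormal in $L^2(\tau)$. They satisfy the Haagerup--Bo\.zejko inequality \cite[Theorem 5.3.4]{BS}
\begin{equation}\label{eq:haag}
 \Big\|\sum_{|u|=r}\alpha_uW_u\Big\|\le(r+1)\Big(\sum_{|u|=r}|\alpha_u|^2\Big)^{1/2},\qquad\alpha_u\in\C.
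\end{equation}

\begin{definition}
The \emph{Wick pencil} of $T\in M_k^n$ is
\[
 \Pi_T=1+\sum_jT_j^2-\sum_jT_js_j .
\]
\end{definition}

The name comes from the following statement: the Wick map sends the geometric series $\sum_uT_ux_u$ to $\Pi_T^{-1}$. This is Anshelevich's generating function \cite{Ans} with matrix coefficients. Compare also \cite{Miy}.

\begin{proposition}\label{prp:wick}
If $\rho(T)<1$, then $\Pi_T$ is invertible and $\Pi_T^{-1}=\sum_uT_uW_u$. Moreover,
\[
 \E[\Pi_T^{-1}]=1,\qquad \E[\Pi_T^{-1}s_j]=T_j,\qquad \D(\Pi_T)=\Re\sum_j\Tr T_j^2 .
\]
\end{proposition}

\begin{proof}
Put $F_r=\sum_{|u|=r}T_uW_u$ and $F_{-1}=0$. By \eqref{eq:rho} and \eqref{eq:haag}, applied entrywise, the series $F=\sum_rF_r$ converges in norm. By \eqref{eq:rec},
\[
 F_{r+1}=\Big(\sum_jT_js_j\Big)F_r-\Big(\sum_jT_j^2\Big)F_{r-1},\qquad r\ge0 .
\]
Summing gives $\Pi_TF=1$. Since the algebra is finite, $F=\Pi_T^{-1}$. The two expectations follow from centring and orthonormality. Applying them to $tT$ for $0\le t\le1$, we find
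\[
 \frac{d}{dt}\D(\Pi_{tT})=2\Re(\Tr\otimes\tau)\Big[\Pi_{tT}^{-1}\Big(2t\sum_jT_j^2-\sum_jT_js_j\Big)\Big]=2t\Re\sum_j\Tr T_j^2 .
\]
Integration gives the last formula.
\end{proof}

For $k=n=1$ we recover the generating function $(1+t^2-ts)^{-1}$ of the Chebyshev polynomials of the second kind.

\section{Hermitized pencils}\label{s:herm}

For $B\in M_k^n$ and $\epsilon>0$ define
\[
 L_B=1-\sum_jB_js_j,\qquad \ell(B)=\D(L_B),\qquad \ell_\epsilon(B)=(\Tr\otimes\tau)\log(L_B^*L_B+\epsilon^2).
\]
Then $\ell_\epsilon$ decreases to $\ell$ as $\epsilon\downarrow0$. We double the size of the matrices by setting
\[
 \bJ=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
 \bB_j=\begin{pmatrix}0&B_j\\B_j^*&0\end{pmatrix},\qquad
 \bH=\bJ-\sum_j\bB_js_j .
\]
The matrix $\bM=\bM_\epsilon(B)=\E[(\bH-i\epsilon)^{-1}]$ has the form
\begin{equation}\label{eq:M}
 \bM=\begin{pmatrix}iv&b^*\\b&iw\end{pmatrix},\qquad v,w\ge0,\qquad\Tr v=\Tr w .
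\end{equation}
Indeed, $v=\epsilon\E[(L_BL_B^*+\epsilon^2)^{-1}]$ and $w=\epsilon\E[(L_B^*L_B+\epsilon^2)^{-1}]$, both positive definite, and $b=\E[(L_B^*L_B+\epsilon^2)^{-1}L_B^*]$. It satisfies the Dyson equation \cite{HT,HRS}
\begin{equation}\label{eq:dyson}
 \bM^{-1}=\bJ-i\epsilon-\eta_{\bB}(\bM)=\begin{pmatrix}-ip&a\\a^*&-iq\end{pmatrix},
\end{equation}
where
\[
 p=\epsilon+\eta_B(w),\qquad q=\epsilon+\eta_{B^*}(v),\qquad a=1-\sum_jB_jbB_j .
\]
Multiplying out the blocks gives
\begin{equation}\label{eq:blocks}
 bp=wa^*,\qquad ba+wq=1,\qquad pv+ab=1 .
\end{equation}
Put $\bT_j=\bM\bB_j$. The imaginary part of \eqref{eq:dyson} yields
\begin{equation}\label{eq:im}
 \Im\bM=\epsilon\,\bM\bM^*+\eta_{\bT}(\Im\bM).
\end{equation}
Finally, let $g_j$ be the lower left block of $\bT_j\bM$, so that
\begin{equation}\label{eq:g}
 g_j=bB_jb-wB_j^*v .
\end{equation}

\begin{proposition}\label{prp:det}
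We have $\rho(\bT)<1$ and $\big|\ell_\epsilon(B)+\log|\det\bM|\big|\le k$. For every $\dot B\in M_k^n$ and real $t$,
\begin{equation}\label{eq:grad}
 \frac{d}{dt}\Big|_{t=0}\ell_\epsilon(B+t\dot B)=-2\Re\sum_j\Tr(g_j\dot B_j).
\end{equation}
\end{proposition}

\begin{proof}
Since $\Im\bM>0$, equation \eqref{eq:im} shows that $\rho(\bT)<1$ and that $\bT$ is similar to a row contraction. In particular $|\sum_j\Tr\bT_j^2|\le2k$. The Dyson equation says precisely that
\[
 \bM(\bH-i\epsilon)=\Pi_{\bT}.
\]
As $\D(\bH-i\epsilon)=2\ell_\epsilon(B)$, Proposition \ref{prp:wick} gives the bound on $\ell_\epsilon$. It also gives $\E[(\bH-i\epsilon)^{-1}s_j]=\bT_j\bM$. The lower left block of this identity is $\E[(L_B^*L_B+\epsilon^2)^{-1}L_B^*s_j]=g_j$, which proves \eqref{eq:grad}.
\end{proof}

\subsection{Boundedness}

Irreducibility takes the place of the usual lower bound on the covariance.

\begin{proposition}\label{prp:bound}
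The matrices $\bM_\epsilon(B)$ are uniformly bounded when $0<\epsilon\le1$ and $B$ ranges over a compact set of irreducible tuples.
\end{proposition}

\begin{proof}
The positive constants $c,C$ below depend only on the compact set. From \eqref{eq:blocks} and a Schur complement in \eqref{eq:dyson} we get
\[
 b=wa^*p^{-1},\qquad w^{-1}=q+a^*p^{-1}a,\qquad v=p^{-1}-p^{-1}awa^*p^{-1},
\]
and $|\det\bM|=\det w/\det p$. Write $\widetilde X=p^{-1/2}Xw^{1/2}$ for $X\in M_k$. Then $\|\widetilde a\|\le1$, and $\|\widetilde B_j\|\le1$ because $\eta_B(w)\le p$. Also $b=w^{1/2}\,\widetilde a^{\,*}p^{-1/2}$. The definition of $a$ therefore gives
\[
 p^{-1/2}w^{1/2}=\widetilde a+\sum_j\widetilde B_j\,\widetilde a^{\,*}\widetilde B_j .
\]
This matrix has norm at most $n+1$. The squared modulus of its determinant is $|\det\bM|\ge e^{-k-\ell_\epsilon(B)}\ge c$. Its inverse is therefore bounded too, and
\[
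 cw\le p\le Cw .
\]

In particular $\eta_B(w)\le Cw$, whence $\sum_{r<k}\eta_B^r(w)\le Cw$ with a new constant. For a unit vector $y$, the vectors $B_uy$ with $|u|<k$ span $\C^k$, by irreducibility. By compactness, $\sum_{r<k}\eta_B^r(yy^*)\ge c$. Choosing $y$ with $w\ge\|w\|yy^*$, we obtain $w\ge c\|w\|$.

Thus all eigenvalues of $w$ and $p$ are comparable to $\|w\|$. It follows that $\|b\|\le C$ and $\|v\|\le\|p^{-1}\|\le C/\|w\|$. Since $\Tr v=\Tr w$, both $v$ and $w$ are bounded.
\end{proof}

\subsection{Uniqueness}

We now pass to $\epsilon=0$.

\begin{definition}
A matrix $\bM$ is \emph{admissible} for $B$ if it has the form \eqref{eq:M}, solves \eqref{eq:dyson} with $\epsilon=0$, and the tuple $\bT_j=\bM\bB_j$ satisfies $\rho(\bT)\le1$. The tuple $B$ is \emph{self-dual} if it is similar to $B^*$. We denote by $\mathcal U$ the set of irreducible tuples which are not self-dual.
\end{definition}

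A tuple $B$ lies in $\mathcal U$ exactly when the matrices $\bJ\bB_j=\diag(B_j^*,B_j)$ generate the block diagonal algebra $M_k\oplus M_k$. Hence $\mathcal U$ is open and semialgebraic. For admissible $\bM$, the identities \eqref{eq:blocks} and \eqref{eq:im} hold with $\epsilon=0$, and we define $g_j$ by \eqref{eq:g}. Moreover,
\begin{equation}\label{eq:recover}
 \bM\bJ=\begin{pmatrix}b^*&iv\\iw&b\end{pmatrix}=1+\sum_j\bT_j^2,
 \qquad
 \bJ\bB_j=\Big(1+\sum_l\bT_l^2\Big)^{-1}\bT_j .
\end{equation}
The lower right block of the first identity reads
\begin{equation}\label{eq:b}
 b=1+\sum_jg_jB_j .
\end{equation}

\begin{lemma}\label{lem:dich}
Let $B\in\mathcal U$ and let $\bM$ be admissible. Either $v=w=0$ and $\bT$ is the direct sum of the irreducible tuples $(b^*B_j^*)$ and $(bB_j)$, or $v,w>0$ and $\bT$ is irreducible.
\end{lemma}

\begin{proof}
By \eqref{eq:recover}, the unital algebra generated by $\bT$ is the one generated by $M_k\oplus M_k$ and $\bM\bJ$. As $\Tr v=\Tr w$, the matrices $v$ and $w$ vanish together. If they vanish, this algebra is $M_k\oplus M_k$. Otherwise it is $M_{2k}$, and \eqref{eq:im} shows that $\Im\bM=\diag(v,w)$ is invertible.
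\end{proof}

\begin{proposition}\label{prp:unique}
Every $B\in\mathcal U$ has at most one admissible matrix.
\end{proposition}

\begin{proof}
Suppose that $\bM_1\ne\bM_2$ are admissible. Put $\bT_j=\bM_1\bB_j$ and $\bT'_j=\bM_2^*\bB_j$. Subtracting the two Dyson equations shows that $X=\bM_1-\bM_2$ satisfies
\[
 X=\bM_1\,\eta_{\bB}(X)\,\bM_2=\sum_j\bT_jX\bT_j'^* .
\]
The tuple $\bT'^*=(\bB_j\bM_2)$ is similar to $(\bM_2\bB_j)$. By Lemma \ref{lem:dich} we may therefore apply Lemma \ref{lem:rigid}, and there is $U\ne0$ with $\bT_jU=U\bT'_j$.

The matrix $\bM_2^*$ also solves the Dyson equation at $\epsilon=0$. So \eqref{eq:recover} holds for it, with $\bT'$ in place of $\bT$ and with the signs of $v$ and $w$ reversed. The second identity in \eqref{eq:recover} shows that $U$ commutes with every $\bJ\bB_j$. Hence $U=\diag(\alpha,\beta)$ with scalars $\alpha,\beta$, not both zero. The first identity gives $\bM_1\bJ U=U\bM_2^*\bJ$, that is,
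\[
 b_1=b_2,\qquad \beta v_1=-\alpha v_2,\qquad \alpha w_1=-\beta w_2 .
\]
Let $t_i=\Tr v_i=\Tr w_i$. Then $|\beta|t_1=|\alpha|t_2$ and $|\alpha|t_1=|\beta|t_2$, and adding these gives $t_1=t_2$. If this number is zero, all the $v_i$ and $w_i$ vanish. Otherwise $\beta=-\alpha\ne0$. In both cases $\bM_1=\bM_2$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:C1}
The function $\ell$ is finite and locally Lipschitz on the set of irreducible tuples. Every $B\in\mathcal U$ has exactly one admissible matrix, which is a continuous semialgebraic function of $B$. On $\mathcal U$ the function $\ell$ is $C^1$, with derivative given by the right-hand side of \eqref{eq:grad}.
\end{theorem}

\begin{proof}
By Propositions \ref{prp:det} and \ref{prp:bound}, the functions $\ell_\epsilon$ and their gradients are locally bounded on the irreducible tuples, uniformly in $\epsilon\le1$. This gives the first claim.

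Let $(B',\epsilon)\to(B,0)$ with $B\in\mathcal U$. The matrices $\bM_\epsilon(B')$ stay bounded, and each of their limit points is admissible for $B$. By Proposition \ref{prp:unique} they converge. Thus $\bM_\epsilon$ converges locally uniformly on $\mathcal U$ to the unique admissible matrix, and we may pass to the limit in \eqref{eq:grad}. Admissibility is a semialgebraic condition on the pair $(B,\bM)$.
\end{proof}

\section{Holomorphic families}\label{s:fam}

Let $\Omega\subset\C$ be a domain and $B\colon\Omega\to M_k^n$ a holomorphic map whose values are all irreducible. We say that $B$ is \emph{moving} if $\Tr B_u$ is non-constant for some word $u$. In this section $B$ is moving, and we put
\[
 \nu=\partial\bar\partial\,\ell(B(\lambda))\ge0,\qquad
 \Lambda=\{\lambda\in\Omega: B(\lambda)\text{ is self-dual}\}.
\]
The set $\Lambda$ is closed in $\Omega$ and has zero area. Indeed, on $\Lambda$ the non-constant holomorphic function $\Tr B_u$ agrees with the antiholomorphic function $\Tr(B^*)_u$, and this is a non-trivial real analytic equation.

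\begin{proposition}\label{prp:ac}
Suppose that $\Omega$ and $B$ are semialgebraic. On $\Omega\setminus\Lambda$ the measure $\nu$ has a semialgebraic density with respect to area. The set $\Lambda$ lies in a real algebraic curve, and $\nu|_\Lambda$ is absolutely continuous with respect to arc length.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:C1}, the first partial derivatives of $\ell(B(\lambda))$ are continuous and semialgebraic on $\Omega\setminus\Lambda$. Let $h$ be one of them, restricted to a closed rectangle in this set. On each horizontal or vertical segment, $h$ is continuous, and is $C^1$ and monotone on each of a bounded number of pieces. It is therefore absolutely continuous on these segments, with uniformly bounded variation. By Fubini's theorem its distributional derivatives are integrable and agree with its pointwise derivatives. This proves the first claim.

The set $\Lambda$ is semialgebraic with empty interior, so it lies in a curve. Since $\ell(B(\lambda))$ is locally Lipschitz on $\Omega$, testing against a cut-off function shows that a disc of radius $r$ has $\nu$-mass $O(r)$, locally uniformly. Hence $\nu$ vanishes on sets of zero length.
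\end{proof}

\begin{proposition}\label{prp:inv}
If $\nu$ vanishes on an open disc $O\subset\Omega$, then $L_{B(\lambda)}$ is invertible for every $\lambda\in O$.
\end{proposition}

\begin{proof}
On $O\setminus\Lambda$ we regard the entries of the admissible matrix, and the $g_j$, as functions of $\lambda$.

\emph{Step 1: the $g_j$ and $b$ extend holomorphically to $O$.} Let $\dot B\colon\C\to M_k^n$ be a polynomial map. Since $\ell(B(\lambda))$ is harmonic on $O$, the functions
\[
 h_t(\lambda)=t^{-1}\big(\ell(B(\lambda)+t\dot B(\lambda))-\ell(B(\lambda))\big),\qquad t>0,
\]
are subharmonic. By Theorem \ref{thm:C1} they are locally uniformly bounded as $t\downarrow0$, and they converge off $\Lambda$ to $-2\Re\sum_j\Tr(g_j\dot B_j)$. By dominated convergence this limit has a non-negative distributional Laplacian on $O$.

Replacing $\dot B$ by $-\dot B$ and $\pm i\dot B$, we see that $\sum_j\Tr(g_j\dot B_j)$ is a harmonic distribution. In particular, $g_j$ and $\lambda g_j$ are both harmonic. Since $\partial\bar\partial(\lambda g_j)=\lambda\,\partial\bar\partial g_j+\bar\partial g_j$, we get $\bar\partial g_j=0$ on $O$. By \eqref{eq:b} the same holds for $b$.

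\emph{Step 2: $v=w=0$ on $O\setminus\Lambda$.} Otherwise, by continuity and Lemma \ref{lem:dich}, we have $v,w>0$ on a small disc. There also $p>0$, because $\diag(p,q)=\bM^{-1}(\Im\bM)(\bM^*)^{-1}$. By Step 1, the matrices $a=1-\sum_jB_jbB_j$ and
\[
 K_j=wB_j^*v=bB_jb-g_j
\]are holomorphic. By \eqref{eq:blocks}, so are
\[
 wa^*v=bpv=b(1-ab)\qquad\text{and}\qquad v^{-1}b^*w^{-1}=(pv)^{-1}a=(1-ab)^{-1}a .
\]
Inserting $1=a^*+\sum_jB_j^*b^*B_j^*$ between $w$ and $v$, we find that
\[
 wv=wa^*v+\sum_jK_j\,(v^{-1}b^*w^{-1})\,K_j
\]
is holomorphic. Hence so is $(wv)^{-1}K_j=v^{-1}B_j^*v$. The traces of all words in $B^*$ are then both holomorphic and antiholomorphic on the small disc. They are thus constant, which is impossible since $B$ is moving.

\emph{Step 3: conclusion.} Put $S_j=bB_j$, a holomorphic tuple on $O$. By Step 2, \eqref{eq:blocks} and Lemma \ref{lem:dich}, we have $ba=1$ and $\rho(S)\le1$ off $\Lambda$. By continuity both hold on all of $O$. Thus $b$ is invertible and
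\[
 b=1+\sum_jS_j^2,\qquad B_j=\Big(1+\sum_lS_l^2\Big)^{-1}S_j,\qquad bL_B=\Pi_S .
\]
The second identity shows that $S$ is irreducible. By the third and Proposition \ref{prp:wick}, it remains to prove that $\rho(S)<1$ on $O$.

If not, the maximum principle gives $\rho(S)\equiv1$. Consider the determinant of the linear map
\[
 X\longmapsto X-\sum_jS_j(\lambda)XS_j(\lambda')^* .
\]
It is holomorphic in $(\lambda,\overline{\lambda'})$, and it vanishes for $\lambda=\lambda'$ by the Perron--Frobenius theorem. It therefore vanishes identically. By Lemma \ref{lem:rigid} and Schur's lemma, all the tuples $S(\lambda)$ are similar. Then so are all the $B(\lambda)$, which again is impossible.
\end{proof}

\section{Matrices of polynomials}\label{s:matrix}

Let $P\in M_m(R)$, and write $\mu_P$ for the Brown measure of $P(s)$. The results below are clear when $P$ is constant, so we assume that it is not. We use the Fornasini--Marchesini realization of $P$, as in \cite{HKV}.

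Let $\mathsf r_j\colon R\to R$ delete a final letter $x_j$ and annihilate all other words, so that
\begin{equation}\label{eq:shift}
 y=y(0)+\sum_j(\mathsf r_jy)\,x_j .
\end{equation}
Let $V\subset R^m$ be the smallest subspace that is stable under all the $\mathsf r_j$ and contains the vectors $\mathsf r_j(Pe)$, $e\in\C^m$. It is finite dimensional. Define
\[
 N_j=\mathsf r_j|_V,\qquad \beta_j\colon\C^m\to V,\ e\mapsto\mathsf r_j(Pe),\qquad \gamma\colon V\to\C^m,\ y\mapsto y(0),
\]
and, for $\lambda\notin\sigma(P(0))$,
\begin{equation}\label{eq:B}
 B_j(\lambda)=N_j+\beta_j(\lambda-P(0))^{-1}\gamma .
\end{equation}

\begin{lemma}\label{lem:lin}
For $\lambda\notin\sigma(P(0))$, the operator $\lambda-P(s)$ is invertible if and only if $L_{B(\lambda)}$ is, and
\[
 \D(\lambda-P(s))=\log|\det(\lambda-P(0))|^2+\ell(B(\lambda)).
\]
Similarly, for $Y\in M_N^n$,
\[
 \det(\lambda-P(Y))=\det(\lambda-P(0))^N\det\Big(1-\sum_jB_j(\lambda)\otimes Y_j\Big).
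\]
\end{lemma}

\begin{proof}
The $N_j$ lower the degree, so $1-\sum_jN_jx_j$ is unitriangular in a suitable basis. Comparing coefficients gives $P=P(0)+\gamma(1-\sum_jN_jx_j)^{-1}\sum_j\beta_jx_j$. The two Schur complements of
\[
 \begin{pmatrix}1-\sum_jN_jx_j&\sum_j\beta_jx_j\\ \gamma&\lambda-P(0)\end{pmatrix}
\]
are thus $\lambda-P$ and $1-\sum_jB_j(\lambda)x_j$. All the claims follow.
\end{proof}

\begin{lemma}\label{lem:blocks}
There is a finite set $\Sigma\supset\sigma(P(0))$ with the following property. On each simply connected semialgebraic domain $\Omega\subset\C\setminus\Sigma$, the tuple $B(\lambda)$ is similar to a block triangular tuple whose diagonal blocks $B^{(i)}(\lambda)$ are holomorphic, semialgebraic and irreducible throughout $\Omega$. Each block is either identically zero or moving.
\end{lemma}

\begin{proof}
Over the algebraic closure of $\C(\lambda)$, conjugate $B$ to block triangular form with irreducible diagonal blocks. By Burnside's theorem, for each block some finite set of words in it is a basis of the full matrix algebra. This amounts to the non-vanishing of a determinant. Let $\Sigma$ consist of $\sigma(P(0))$, the poles and branch points of the finitely many algebraic functions involved, and the zeros of these determinants and of the determinant of the conjugating matrix. On $\Omega$ these algebraic functions have holomorphic semialgebraic branches. This gives the first claim.

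Suppose that $B^{(i)}$ is not moving, and let $u$ be a non-empty word. The eigenvalues of $B^{(i)}_u$ are constant, since the traces of its powers are. They are eigenvalues of $B_u(\lambda)$ for all $\lambda\in\Omega$. By rationality they are also eigenvalues of $B_u(\infty)=N_u$, so they are zero. The trace thus vanishes on the span of the non-empty words in $B^{(i)}$. This span is an ideal in a full matrix algebra, so it is zero.
\end{proof}

\begin{theorem}\label{thm:main}
Let $P\in M_m(R)$.
\begin{enumerate}
\item The support of $\mu_P$ is $\sigma(P(s))$.
\item The measure $\mu_P$ is the sum of finitely many atoms, of a measure that is absolutely continuous with respect to arc length on a real algebraic curve, and of a measure with a semialgebraic density with respect to area.
\item This density is real analytic outside a real algebraic curve, and it is positive almost everywhere on $\sigma(P(s))$.
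\end{enumerate}
\end{theorem}

\begin{proof}
Choose a direction in which no line meets $\Sigma$ twice. Remove from $\C$ the closed rays issuing from the points of $\Sigma$ in this direction, or else those in the opposite direction. This gives two simply connected semialgebraic domains that cover $\C\setminus\Sigma$. On each of them, \eqref{eq:brown} and Lemmas \ref{lem:lin} and \ref{lem:blocks} give
\begin{equation}\label{eq:sum}
 \mu_P=\frac1{\pi m}\sum_i\partial\bar\partial\,\ell(B^{(i)}(\lambda)).
\end{equation}
Every term is a non-negative measure, and the zero blocks contribute nothing. Assertion (2) now follows from Proposition \ref{prp:ac}.

Let $\lambda\notin\Sigma\cup\supp\mu_P$. Each term of \eqref{eq:sum} vanishes on a disc around $\lambda$. By Proposition \ref{prp:inv}, all the $L_{B^{(i)}(\lambda)}$ are invertible; for a zero block this operator is $1$. Hence $L_{B(\lambda)}$ is invertible, and so is $\lambda-P(s)$. We have shown that $\sigma(P(s))\setminus\supp\mu_P$ is contained in the finite set $\Sigma$. As the support is closed, any point of this difference would be isolated in the spectrum. It would then be an atom by Section \ref{s:brown}, which is absurd. This proves (1).

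Finally, choose a real algebraic curve that carries the singular part and outside which the density is real analytic. On a component of its complement, the density is either positive almost everywhere or identically zero. In the second case the component misses the spectrum, by (1). This proves (3).
\end{proof}

Circular and elliptic variables, and their adjoints, are linear combinations of semicircular ones. The theorem therefore applies to all $*$-polynomials in them. When no adjoints occur we can say more.

\begin{corollary}\label{cor:circ}
Let $c_1,\dots,c_d$ be free circular variables. The Brown measure of a square matrix of polynomials in $c_1,\dots,c_d$ is absolutely continuous with respect to area, apart from finitely many atoms. For a non-constant scalar polynomial it is equivalent to area measure on the spectrum.
\end{corollary}

\begin{proof}
Write $c_j=(s_{2j-1}+is_{2j})/\sqrt2$. On polynomials in the $x_{2j-1}+ix_{2j}$ we have $\mathsf r_{2j}=i\,\mathsf r_{2j-1}$. Hence $B_{2j}=iB_{2j-1}$, and the same holds for each block. For a self-dual block this relation would also hold for the adjoints, giving $iB_{2j-1}^*=-iB_{2j-1}^*$, so that the block is zero. But a moving block is nowhere self-dual unless it vanishes at that point. Its zeros are isolated, and they carry no mass by Proposition \ref{prp:ac}. So \eqref{eq:sum} is absolutely continuous off $\Sigma$. The last claim follows from Theorem \ref{thm:main}(3) and Lemma \ref{lem:atoms} below.
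\end{proof}

\section{Scalar polynomials}\label{s:scalar}

For $m=1$ the atoms and the curve can be located. The absence of atoms is a consequence of known results.

\begin{lemma}\label{lem:atoms}
If $P\in R$ is not constant, then $\mu_P$ has no atoms.
\end{lemma}

\begin{proof}
A non-constant self-adjoint polynomial in $s$ has a H\"older continuous distribution function \cite[Theorem 1.1]{BM}. Applied to $(\lambda-P)^*(\lambda-P)$, this gives $\D(\lambda-P(s))>-\infty$ for every $\lambda$. By \eqref{eq:brown} there is no atom at $\lambda$.
\end{proof}

A non-constant $Q\in R$ is \emph{composite} if $Q=f(Q')$ for some $Q'\in R$ and some $f\in\C[t]$ of degree at least two. Every non-constant $P$ can be written as $f(Q)$ with $Q$ non-composite, by taking $Q$ of minimal degree. Vol\v ci\v c's free Bertini theorem \cite{Vol} states that, for non-composite $Q$, the polynomial $Q-\lambda$ is irreducible in $R$ for all but finitely many $\lambda\in\C$.

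\begin{definition}
A line $\mathcal L\subset\C$ is an \emph{axis} of $Q$ if, for every $N$ and every tuple $Y$ of Hermitian $N\times N$ matrices, the eigenvalues of $Q(Y)$, with multiplicities, are symmetric under the reflection in $\mathcal L$.
\end{definition}

In the next two lemmas, $Q$ is non-constant with $Q(0)=0$, and $B(\lambda)$ is its tuple \eqref{eq:B}, defined for $\lambda\ne0$. The first lemma is essentially in \cite{HKV}. We include a direct proof.

\begin{lemma}\label{lem:irr}
If $Q-\lambda$ is irreducible in $R$, then the tuple $B(\lambda)$ is irreducible.
\end{lemma}

\begin{proof}
With $F=1-Q/\lambda$ we have $B_jy=\mathsf r_j(y-y(0)F)$ for $y\in V$. Let $V'\ne0$ be an invariant subspace. If $z\in V'$ and $z(0)=0$, then \eqref{eq:shift} gives
\[
 z=\sum_j(B_jz)\,x_j,
\]
where the $B_jz\in V'$ have lower degree. A non-zero $y\in V'$ of minimal degree therefore has $y(0)\ne0$, and we normalize it so that $y(0)=1$. Applying the displayed formula to $z-z(0)y$ for arbitrary $z\in V'$, we get $V'\subset yR$ by induction on the degree.

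Now $F=y-\sum_j(B_jy)x_j$ lies in $yR$, and $\deg y<\deg F$. As $F$ is irreducible, $y=1$. Then $V'$ contains $\mathsf r_jQ=\lambda B_j1$, so it is stable under all the $\mathsf r_j$. Hence $V'=V$.
\end{proof}

\begin{lemma}\label{lem:axis}
The set $\Lambda$ of those $\lambda\ne0$ for which $B(\lambda)$ is self-dual is either finite or contained in an axis of $Q$.
\end{lemma}

\begin{proof}
Let $\lambda\in\Lambda$ and let $Y$ be a Hermitian tuple of size $N$. By Lemma \ref{lem:lin},
\[
 \det(1-Q(Y)/\lambda)=\det\Big(1-\sum_jB_j(\lambda)\otimes Y_j\Big),
\]
and self-duality makes this number real. Replace $Y$ by $tY$ with $t$ real, and take the coefficient of $t^{N\deg Q}$. We find that $\lambda^{-N}\det Q_{\mathrm{top}}(Y)$ is real, where $Q_{\mathrm{top}}$ is the homogeneous part of $Q$ of top degree.

For $N>\deg Q$, the polynomial $Q_{\mathrm{top}}$ is not an identity of $M_N$. By Amitsur's theorem that generic matrices generate a domain \cite{Row}, it then takes an invertible value on $M_N^n$. By Zariski density it does so at a Hermitian tuple. Hence, for $\lambda,\lambda_0\in\Lambda$, the number $(\lambda/\lambda_0)^N$ is real for all large $N$. Thus $\Lambda\subset\lambda_0\mathbb R$.

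If $\Lambda$ is infinite, the polynomial $\det(1-tQ(Y)/\lambda_0)$ is real for infinitely many real $t$. It therefore has real coefficients, and $\lambda_0\mathbb R$ is an axis.
\end{proof}

\begin{theorem}\label{thm:scalar}
Let $P=f(Q)\in R$ be non-constant, with $Q$ non-composite. Then $\mu_P$ has no atoms. Either $\mu_P$ is equivalent to area measure on $\sigma(P(s))$, or $Q$ has an axis $\mathcal L$ such that the singular part of $\mu_P$ is carried by $f(\mathcal L)$.
\end{theorem}

\begin{proof}
Translating $Q$, we may assume that $Q(0)=0$. By Vol\v ci\v c's theorem and Lemma \ref{lem:irr}, the tuple $B(\lambda)$ of $Q$ is irreducible outside a finite set. There is thus a single block in Lemma \ref{lem:blocks}. By \eqref{eq:sum}, Proposition \ref{prp:ac} and Lemma \ref{lem:atoms}, the singular part of $\mu_Q$ is carried by $\Lambda$ and has no atoms. By Lemma \ref{lem:axis}, it is zero or carried by an axis.

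Finally, $\mu_P=f_*\mu_Q$, and $f_*$ preserves absolute continuity. When $\mu_P$ is absolutely continuous, it is equivalent to area on the spectrum by Theorem \ref{thm:main}(3).
\end{proof}

\begin{remark}
Taking $N=1$ in the definition of an axis gives $P(\mathbb R^n)\subset f(\mathcal L)$. So $\mu_P$ is absolutely continuous whenever $P(\mathbb R^n)$ has an interior point, as for $P=x_1x_2+ix_1$. The second alternative does occur, for instance for self-adjoint $Q$. An axis need not carry mass, however. The real line is an axis of $x_1x_2$, while $s_1s_2$ is $R$-diagonal and has a rotation invariant Brown measure. We do not determine which axes carry mass.
\end{remark}

We end with the consequence for random matrices.

\begin{corollary}
Let $P\in R$, and let $G^{(N)}$ be an $n$-tuple of independent normalized GUE matrices of size $N$. The spectrum of $P(G^{(N)})$ converges in probability, in Hausdorff distance, to $\supp\mu_P$.
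\end{corollary}

\begin{proof}
By \cite{HT}, almost surely $\|y(G^{(N)})\|\to\|y(s)\|$ for every $y\in R$. Hence the norms of $P(G^{(N)})$ are bounded. Taking $y=C-(\lambda-P)^*(\lambda-P)$ with $C$ large, we also see that the least singular value of $\lambda-P(G^{(N)})$ converges to that of $\lambda-P(s)$. These quantities are $1$-Lipschitz in $\lambda$, so the convergence is locally uniform. Thus all eigenvalues eventually lie in any given neighbourhood of $\sigma(P(s))$, which equals $\supp\mu_P$ by Theorem \ref{thm:main}.

Conversely, cover $\supp\mu_P$ by finitely many small open discs centred on it. Each has positive mass. The empirical eigenvalue distribution converges weakly in probability to $\mu_P$ \cite[Theorem 1.1]{CKMYZ}. So, with probability tending to one, each disc contains an eigenvalue.
\end{proof}

\end{document}
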